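\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{mc}[theorem]{Main Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\rp}{{\rm rp}}
\newcommand{\core}{{\rm core}}
\newcommand{\gB}{{\mathfrak B}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cat}{{}^\frown}
\newcommand{\tv}[1]{[\![#1]\!]}
\renewcommand{\thesubsection}{\arabic{section}(\Alph{subsection})}

\begin{document}

\title{Saturation of reduced powers detects simplicity}
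\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that every uncountable cardinal $\lambda$ carries a regular filter $D$ with the following property. If $M$ is a model of a complete countable theory $T$ in which every formula is equivalent to an atomic one, then $M^\lambda/D$ is $\lambda^+$-saturated iff it is atomically $\lambda^+$-saturated iff $T$ is simple. So simplicity is a dividing line in Keisler's order for reduced powers, already at $\aleph_1$. The Malliaris--Shelah theorem for ultrapowers uses a supercompact cardinal. We also determine which regular filters saturate a given stable theory. The stable theories form exactly two classes. Shelah's conjecture on theories without the finite cover property fails as stated, and we prove a corrected form.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}
\medskip

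\noindent \S0 \quad Introduction

\smallskip
\noindent \S1 \quad The stable case
\begin{enumerate}
\item[{}] [A gluing property of $D$ is necessary for saturating any theory. It gives a local to global principle, from which we get definitions of types modulo $D$ and the classification of the stable theories.]
\end{enumerate}

\noindent \S2 \quad Eliminating simple problems
\begin{enumerate}
\item[{}] [We study a finite game which describes solving problems of simple theories along a well order. We show that $\aleph_1$ demands can be reduced to demands on the first stage.]
\end{enumerate}

\noindent \S3 \quad The filter
\begin{enumerate}
\item[{}] [We solve freely all the problems of simple theories, and make $\cP(\lambda)/D$ saturated. By \S2 no non-simple theory is saturated. We end with what is missing for ultrafilters.]
\end{enumerate}

\section{Introduction}

\subsection{Background and results}\

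Keisler's order \cite{Ke} compares countable theories by the regular ultrafilters which saturate their ultrapowers. Much of its interest is that it finds, from the outside, dividing lines which were first defined syntactically. By Shelah \cite[Ch.VI,\S5]{Shc} the stable theories form its two lowest classes, separated by the finite cover property (fcp). By Malliaris--Shelah \cite{MSopt}, if there is a supercompact cardinal then some regular ultrafilter, on a cardinal above it, saturates exactly the simple theories. The ZFC dividing line of \cite{MSdiv} comes from a chain condition on a quotient Boolean algebra, and the ultrafilters built in that way saturate no non-low theory.

In \cite{Sh} Shelah began the parallel theory for reduced powers. He defined the order $\trianglelefteq^{\rp}_\lambda$, using regular filters and atomic types, and proved that ${\rm SOP}_3$ implies maximality. He asked for a treatment of simple theories without large cardinals, and for a solution of the stable case, on which he made a conjecture \cite[0.5]{Sh}. Our main result is the following. Here and below $T$ is complete and countable, has infinite models, and every formula is equivalent in $T$ to an atomic one.

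\begin{theorem}[ZFC]\label{A}
For every $\lambda>\aleph_0$ there is a regular filter $D$ on $\lambda$ such that for every $T$ and every $M\models T$ the following are equivalent:
\begin{enumerate}
\item[(a)] $T$ is simple,
\item[(b)] $M^\lambda/D$ is $(\lambda^+,\text{atomic})$-saturated,
\item[(c)] $M^\lambda/D$ is $\lambda^+$-saturated.
\end{enumerate}
In particular, if $T_1\trianglelefteq^{\rp}_\lambda T_2$ and $T_2$ is simple then $T_1$ is simple.
\end{theorem}

One filter serves all the simple theories, including the non-low ones, and there is no assumption on cardinal arithmetic. For stable theories we can describe all the relevant filters. The two properties in the next theorem are defined in \ref{glue}.

\begin{theorem}\label{B}
Let $D$ be a regular filter on $\lambda>\aleph_0$.

1) If $T$ does not have the fcp, then $D$ saturates $T$ iff $D$ has gluing.

2) If $T$ is stable with the fcp, then $D$ saturates $T$ iff $D$ has gluing and avoidance.

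3) Under $\trianglelefteq^{\rp}$, the theories without the fcp form the least class. The stable theories with the fcp form a second class, strictly below every unstable theory.
\end{theorem}

Conjecture 0.5 of \cite{Sh} asserts that no condition on $D$ is needed in part (1). This is false, see \ref{counter}. Every ultrafilter has gluing, so Theorem \ref{B} extends the classical theorem.

The filter of Theorem \ref{A} is generated by free solutions of problems, as in \cite[\S4]{Sh}, on a Boolean algebra provided by \cite{MSdiv}. The difficulty is to see that nothing else gets solved. The algebra has antichains of size $\lambda$, so the chain condition arguments of \cite{MSdiv}, \cite{MSopt} do not apply. Instead, given a supposed solution of a non-simple problem, we eliminate the generators it uses, from the top stage downward. Each elimination uses the local character of forking and replaces a tree of demands by a higher tree. The main point of \S2 is to arrange this so that it terminates.

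For Theorem \ref{B}, the last step (choosing a member of a long Morley sequence) follows \cite[Ch.VI,\S5]{Shc}. What is new is how to find a definition of the type when the ranks are not constant modulo $D$. The passage from (b) to (c) through the saturation of $\cP(\lambda)/D$ follows the idea of \cite{Sh17}. For related work see \cite{U} on Boolean-valued models and \cite{DFV} on full saturation of reduced products.

\subsection{Further questions}\

We do \emph{not} remove the large cardinal from the theorem of \cite{MSopt} on ultrafilters. By \ref{ultra}, a positive answer to the following in ZFC would remove it.

\begin{question}
Can the construction of \S3 be arranged, for some $\lambda$, so that the Stone space of $\cP(\lambda)/D^*$ has a $P_{\lambda^+}$-point, where $D^*$ is the filter from \ref{ultra}?
\end{question}

\begin{question}
Do $\trianglelefteq^{\rp}$ and Keisler's order agree on the simple theories?
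\end{question}

\subsection{Preliminaries}\

\begin{convention}
1) $\lambda$ is uncountable and $D$ is a regular filter on $\lambda$. So there are finite sets $w_t\subseteq\lambda$ for $t<\lambda$ such that $\{t:\alpha\in w_t\}\in D$ for every $\alpha<\lambda$.

2) A set is \emph{null} when its complement is in $D$, and $A\subseteq_D B$ means that $A\setminus B$ is null.

3) Variables and parameters may be finite tuples. For a function $c$ from $\lambda$ to tuples of $M$, let $\tv{\varphi(c)}=\{t:M\models\varphi(c(t))\}$. Let $\psi^1=\psi$ and $\psi^0=\neg\psi$.
\end{convention}

\begin{definition}
1) A \emph{problem} in $M$ is a sequence $\langle\varphi_\alpha(x,c_\alpha):\alpha<\lambda\rangle$, with each $c_\alpha$ a function on $\lambda$, such that for every finite $u\subseteq\lambda$
\[
A_u:=\tv{\exists x\textstyle\bigwedge_{\alpha\in u}\varphi_\alpha(x,c_\alpha)}\in D.
\]
A \emph{solution} is a function $g$ with $\tv{\varphi_\alpha(g,c_\alpha)}\in D$ for every $\alpha$.

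2) $D$ \emph{saturates} $T$ when every problem in a model of $T$ has a solution. This says that $M^\lambda/D$ is $(\lambda^+,\text{atomic})$-saturated for every $M\models T$.

3) $T_1\trianglelefteq^{\rp}_\lambda T_2$ when every regular filter on $\lambda$ which saturates $T_2$ saturates $T_1$. Omitting $\lambda$ means for every $\lambda$.
\end{definition}

\begin{observation}\label{refine}
1) A problem has a solution iff there are $B_\alpha\in D$ with $\bigcap_{\alpha\in u}B_\alpha\subseteq A_u$ for every finite $u$.

2) If every problem in one model of $T$ has a solution then $D$ saturates $T$.
\end{observation}

\begin{proof}
1) Given $g$, let $B_\alpha=\tv{\varphi_\alpha(g,c_\alpha)}$. Given the $B_\alpha$, let $g(t)$ realize $\{\varphi_\alpha(x,c_\alpha(t)):\alpha\in w_t,\ t\in B_\alpha\}$.

2) For each $t$, copy into the given model the pattern of consistency of the finitely many formulas $\varphi_\alpha(x,c_\alpha(t))$, $\alpha\in w_t$. This does not change $A_u\cap\{t:u\subseteq w_t\}$. Now use part (1).
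\end{proof}

A formula has the \emph{fcp} when it has arbitrarily large finite minimal inconsistent sets of instances. The local rank $R_\psi(\theta)$ is $\ge0$ when $\theta$ is consistent, and is $\ge r+1$ when for some $c$ both $\theta\wedge\psi(x,c)$ and $\theta\wedge\neg\psi(x,c)$ have rank $\ge r$. So ``$R_\psi(\theta(x,b))\ge r$'' is a first order property of $b$.

\begin{fact}[{\cite[Ch.II,III]{Shc}}]\label{stable}
Every unstable theory has the fcp. If $T$ is stable then for every $\psi(x,y)$:
\begin{enumerate}
\item[(a)] $R_\psi(x=x)$ is finite,
\item[(b)] there is a formula $\delta_\psi(y,z)$ such that every complete $\psi$-type over a model is defined by an instance of $\delta_\psi$ over that model,
\item[(c)] there is $K_\psi<\omega$ such that, for every global type $q$, a Morley sequence $\langle a_\ell:\ell<\omega\rangle$ of $q$ over a model over which $q$ is definable satisfies: for every $c$, for all but at most $K_\psi$ of the $\ell$, we have $\models\psi(a_\ell,c)$ iff $\psi(x,c)\in q$.
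\end{enumerate}
\end{fact}

\begin{fact}\label{simple}
1) If $T$ is simple, there is no consistent set $\{\varphi(x,c_\xi):\xi<\omega_1\}$ such that each $\varphi(x,c_\xi)$ forks over $\{c_\zeta:\zeta<\xi\}$.

2) Let $T$ be simple, $A$ countable, $n<\omega$ and $\nu=\beth_{(2^{\aleph_0})^+}$. If no $\varphi(x,c_i)$, $i<\nu$, forks over $A$, then for some $n$ distinct indices the conjunction does not fork over $A$.

3) If $T$ is not simple, then for some $\varphi(x,y)$ one of the following holds:
\begin{enumerate}
\item[$({\rm TP}_1)$] there are $b_\eta$ for $\eta\in{}^{\omega>}\omega$ such that the formulas $\varphi(x,b_\eta)$ are consistent along each branch, and any two with incomparable indices are contradictory,
\item[$({\rm TP}_2)$] there are $b_{r,\ell}$ for $r,\ell<\omega$ such that formulas $\varphi(x,b_{r,\ell})$ from pairwise distinct rows $r$ are consistent, and any two in one row are contradictory.
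\end{enumerate}
\end{fact}

Part (1) is local character. Part (2) is the chain condition, which goes back to \cite{Sh93}: non-forking instances along an $A$-indiscernible sequence have a non-forking conjunction (see \cite[Ch.2]{W}), and one applies the Erd\H os--Rado extraction of indiscernibles. Part (3) is \cite[Ch.III,7.11]{Shc}; see also \cite{KKS}.

\begin{fact}[{the Existence Theorem of \cite{MSdiv}}]\label{exist}
Let $\gB$ be a complete $\lambda^+$-c.c.\ Boolean algebra of cardinality $\le2^\lambda$. Then there is a homomorphism $\mathbf j$ from $\cP(\lambda)$ onto $\gB$ such that $D_0=\mathbf j^{-1}\{1\}$ is a regular $\lambda^+$-good filter.
\end{fact}

Here \emph{good} means: if $C_u\in D_0$ for finite $u\subseteq\lambda$, and $C_u$ decreases with $u$, then there are $C'_\alpha\in D_0$ with $\bigcap_{\alpha\in u}C'_\alpha\subseteq C_u$ for every non-empty finite $u$. The filter of \cite{MSdiv} is excellent, and it is proved there that this implies good.

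\section{The stable case}

\begin{definition}\label{glue}
1) $D$ has \emph{gluing} when the following holds. Suppose $A_\alpha\subseteq\lambda$ and $f_\alpha$ is a function on $\lambda$ for $\alpha<\lambda$, and each set $\{t\in A_\alpha\cap A_\beta:f_\alpha(t)\ne f_\beta(t)\}$ is null. Then for some $f$, each set $\{t\in A_\alpha:f(t)\ne f_\alpha(t)\}$ is null.

2) $D$ has \emph{avoidance} when the following holds. Suppose $m,f_\alpha:\lambda\to\omega$ for $\alpha<\lambda$, and $\{t:m(t)>k\}\in D$ for every $k<\omega$. Then for some $f:\lambda\to\omega$, the set $\{t:f(t)<m(t)\}$ and all the sets $\{t:f(t)\ne f_\alpha(t)\}$ belong to $D$.
\end{definition}

Gluing constant functions gives \emph{separation}: if $A_\alpha\cap E_\beta$ is null for all $\alpha,\beta<\lambda$, then there is $C$ such that $A_\alpha\subseteq_D C$ and $C\cap E_\beta$ is null for all $\alpha,\beta$.

\begin{claim}\label{necessary}
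If $D$ saturates $T$ then $D$ has gluing. If in addition $T$ has the fcp then $D$ has avoidance.
\end{claim}

\begin{proof}
For gluing we may assume that the $f_\alpha$ take values in a model of $T$. Use the formulas $x=f_\alpha\vee c_\alpha\ne c'_\alpha$, where $c_\alpha(t)=c'_\alpha(t)$ iff $t\in A_\alpha$. They form a problem, and a solution is as required.

For avoidance, let $\{\varphi(x,b^N_\ell):\ell<N\}$ be minimal inconsistent, for $N$ in an infinite set $X\subseteq\omega$. Let $N(t)$ be the largest member of $X$ which is $\le m(t)$, or $\min X$ if there is none. Let $c_\alpha(t)=b^{N(t)}_\ell$ for $\ell=\min\{f_\alpha(t),N(t)-1\}$. The formulas $\varphi(x,c_\alpha)$ form a problem, as $A_u\supseteq\{t:N(t)>|u|\}\in D$. Given a solution $g$, choose $f(t)<N(t)$ such that $\neg\varphi(g(t),b^{N(t)}_{f(t)})$. Then $f$ is as required.
\end{proof}

\begin{conclusion}\label{counter}
For every $\lambda>\aleph_0$ some regular filter on $\lambda$ saturates no theory. So Conjecture 0.5 of \cite{Sh} fails.
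\end{conclusion}

\begin{proof}
Let $U$ be a regular ultrafilter on $\lambda$. Let $D$ consist of the subsets of $\omega\times\lambda$ all but finitely many of whose sections belong to $U$. It is regular and its quotient algebra is $\cP(\omega)/{\rm fin}$. A Hausdorff gap shows that separation fails, so \ref{necessary} applies. The conjecture asserts $(|\omega^\lambda/D|,\text{atomic})$-saturation for theories without the fcp, and $|\omega^\lambda/D|=2^\lambda\ge\lambda^+$ by regularity.
\end{proof}

The next claim is our substitute for working modulo an ultrafilter.

\begin{claim}\label{local}
Assume $D$ has gluing, $X\ne\emptyset$ and $P_\alpha(t)\subseteq X$ for $\alpha,t<\lambda$. Say that $g:\lambda\to X$ \emph{works on} $A$ when $\{t\in A:g(t)\notin P_\alpha(t)\}$ is null for every $\alpha$. Let $\cI$ be the family of sets on which some function works.

Then $\cI$ is an ideal (possibly improper) containing the null sets, and any $\le\lambda$ members of $\cI$ have a $\subseteq_D$-upper bound in $\cI$.
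\end{claim}

\begin{proof}
Only the last assertion needs proof. First,
\begin{enumerate}
\item[$(*)$] if $h$ works on each of $\le\lambda$ sets, then it works on a $\subseteq_D$-upper bound of them.
\end{enumerate}
[Why? Separate these sets from the sets $\{t:h(t)\notin P_\alpha(t)\}$, $\alpha<\lambda$.]

Now let $g_\xi$ work on $A_\xi$ for $\xi<\lambda$. By induction on $\gamma\le\lambda$ choose $h_\gamma$ such that, for every $\xi<\gamma$, it works on $A_\xi$ and agrees with $h_{\xi+1}$ on $A_\xi$ outside a null set. Let $h_0$ be arbitrary. Given $h_\gamma$, let $C$ be an upper bound of $\{A_\xi:\xi<\gamma\}$ as in $(*)$, and let $h_{\gamma+1}$ be $h_\gamma$ on $C$ and $g_\gamma$ off $C$. For limit $\gamma$, glue the pairs $(A_\xi,h_{\xi+1})$, $\xi<\gamma$. Lastly apply $(*)$ to $h_\lambda$.
\end{proof}

\begin{definition}
Fix $M$ and $x$. A \emph{scheme} is a formula $\chi(x,y,c)$ where $c$ is a function on $\lambda$ and the tuple of variables $y$ may be empty. A finite sequence $\langle\chi_\ell:\ell<n\rangle$ of schemes, possibly with repetitions, is \emph{consistent at $t$} when
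\[
M\models\forall y_0\dots\forall y_{n-1}\exists x\textstyle\bigwedge_{\ell<n}\chi_\ell(x,y_\ell,c_\ell(t)).
\]
A set $\Gamma$ of schemes is \emph{consistent on $A$} when every finite sequence from $\Gamma$ is consistent at all $t\in A$ outside a null set.
\end{definition}

\begin{claim}\label{define}
Assume $T$ is stable, $D$ has gluing, and $\Gamma$ is a set of $\le\lambda$ schemes consistent on $\lambda$. Then for every $\psi(x,y)$ there is a function $e$ such that $\Gamma\cup\{\psi(x,y)\leftrightarrow\delta_\psi(y,e)\}$ is consistent on $\lambda$.
\end{claim}

\begin{proof}
Let $\cI$ be the family of sets $A$ such that this set of schemes is consistent on $A$ for some $e$. There are $\le\lambda$ finite sequences to consider, and each imposes a condition on $e(t)$, so \ref{local} applies to $\cI$. Assume toward a contradiction that $\lambda\notin\cI$. Below $\bar\chi,\bar\chi'$ range over the finite sequences from $\Gamma$.

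\begin{enumerate}
\item[$(*)_1$] If $\Gamma\cup\{\theta(x,b)\}$ is consistent on $A$ and $c$ is a function, then $A=A^0\cup A^1$ where $\Gamma\cup\{\theta(x,b)\wedge\psi^\varepsilon(x,c)\}$ is consistent on $A^\varepsilon$.
\end{enumerate}
[Why? Let $E^\varepsilon(\bar\chi)$ be the set of $t\in A$ at which $\bar\chi\cat\langle\theta\wedge\psi^\varepsilon\rangle$ is not consistent. At each point of $E^0(\bar\chi)\cap E^1(\bar\chi')$ the sequence $\bar\chi\cat\bar\chi'\cat\langle\theta\rangle$ is not consistent, so this intersection is null. By separation choose $A^1\subseteq A$ such that $E^0(\bar\chi)\subseteq_D A^1$ and $E^1(\bar\chi)\cap A^1$ is null for all $\bar\chi$. Let $A^0=A\setminus A^1$.]

Choose $A\notin\cI$, $\theta(x,b)$ and $r$ such that $\Gamma\cup\{\theta(x,b)\}$ is consistent on $A$ and $R_\psi(\theta(x,b(t)))=r$ for all $t\in A$, with $r$ minimal. There are such triples, as we may take $A=\lambda$ and $\theta=(x=x)$. Let $\rho(y,b)$ say that $R_\psi(\theta(x,b)\wedge\psi(x,y))\ge r$. Let $E(\bar\chi,n)$ be the set of $t\in A$ at which $\bar\chi$, followed by $n$ copies of the scheme $\psi(x,y)\leftrightarrow\rho(y,b)$, is not consistent.

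\begin{enumerate}
\item[$(*)_2$] $E(\bar\chi,n)\in\cI$.
\end{enumerate}
[Why? Suppose not. For $t\in E(\bar\chi,n)$ choose values of the universal variables witnessing the failure, and let $c_0(t),\dots,c_{n-1}(t)$ be the last $n$ of them. Applying $(*)_1$ $n$ times, we get $E'\subseteq E(\bar\chi,n)$ with $E'\notin\cI$, and signs $\varepsilon_\ell$, such that $\Gamma\cup\{\theta'\}$ is consistent on $E'$, where $\theta'=\theta\wedge\bigwedge_{\ell<n}\psi^{\varepsilon_\ell}(x,c_\ell)$. By the minimality of $r$, the set of $t\in E'$ at which $\theta'$ has rank $<r$ belongs to $\cI$. So at some $t\in E'$ the rank of $\theta'$ is $r$ and $\bar\chi\cat\langle\theta'\rangle$ is consistent. At this $t$, each $\theta\wedge\psi^{\varepsilon_\ell}(x,c_\ell)$ has rank $r$, hence $\theta\wedge\psi^{1-\varepsilon_\ell}(x,c_\ell)$ has rank $<r$. So $\varepsilon_\ell=1$ iff $\rho(c_\ell(t),b(t))$. Hence $\theta'$ implies the $n$ chosen instances of the scheme, contradicting the choice of the witnesses.]

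By \ref{local} there is $C\in\cI$ with $E(\bar\chi,n)\subseteq_D C$ for all $\bar\chi,n$. So $\Gamma\cup\{\psi(x,y)\leftrightarrow\rho(y,b)\}$ is consistent on $A\setminus C$. By \ref{stable}(b) and compactness there is $n$ such that, whenever $n$ copies of this scheme are consistent at $t$, the formula $\rho(y,b(t))$ is equivalent to $\delta_\psi(y,e(t))$ for some $e(t)$. The resulting $e$ shows that $A\setminus C\in\cI$. So $A\in\cI$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
1), 2) The conditions are necessary by \ref{necessary}. So let $T$ be stable, let $D$ have gluing, and let $\langle\varphi_\alpha(x,c_\alpha):\alpha<\lambda\rangle$ be a problem in $M$. List the formulas as $\psi_k(x,y_k)$, $k<\omega$, with $\varphi_\alpha=\psi_{k(\alpha)}$, and let $\delta_k,K_k$ be as in \ref{stable} for $\psi_k$. Applying \ref{define} $\omega$ times, we get functions $e_k$ such that
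\[
\{\varphi_\alpha(x,c_\alpha):\alpha<\lambda\}\cup\{\psi_k(x,y_k)\leftrightarrow\delta_k(y_k,e_k):k<\omega\}
\]
is consistent on $\lambda$. In particular,
\begin{enumerate}
\item[$(*)_1$] $\tv{\delta_{k(\alpha)}(c_\alpha,e_{k(\alpha)})}\in D$ for every $\alpha$.
\end{enumerate}

Let $Y_{m,N}$ be the set of $t$ for which there are $a_0,\dots,a_{N-1}$ in $M$ such that, for every $k<m$ and every $c$, at most $K_k$ of the $\ell<N$ violate $\psi_k(a_\ell,c)\leftrightarrow\delta_k(c,e_k(t))$. This is a first order property of $\langle e_k(t):k<m\rangle$.

\begin{enumerate}
\item[$(*)_2$] $Y_{m,N}\in D$. If $T$ does not have the fcp then $\bigcap_NY_{m,N}\in D$.
\end{enumerate}
[Why? Let $\chi$ be the conjunction of the first $m$ defining schemes. If the set of all instances of $\chi$ at $t$ is consistent, extend it to a global type; by \ref{stable}(c), $t\in Y_{m,N}$ for all $N$. This holds for any parameters in any model of $T$. So by compactness, for each $N$ there is $n$ such that $t\in Y_{m,N}$ whenever $n$ copies of $\chi$ are consistent at $t$. Without the fcp, one $n$ implies the consistency of all the instances.]

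Suppose $t\in Y_{m(t),N(t)}$, with witnesses $a_\ell(t)$. If $k(\alpha)<m(t)$, call $\ell$ \emph{bad for $\alpha$ at $t$} when it violates the equivalence above for $k=k(\alpha)$ and $c=c_\alpha(t)$. There are at most $K_{k(\alpha)}$ such $\ell$.

If $T$ does not have the fcp, let $m(t)\le|w_t|$ be maximal with $t\in\bigcap_NY_{m(t),N}$. Take $N(t)>\sum_{\alpha\in w_t}K_{k(\alpha)}$, and choose $f(t)<N(t)$ which is bad for no $\alpha\in w_t$.

If $D$ has avoidance, let $m(t)=N(t)\le|w_t|$ be maximal with $t\in Y_{m(t),m(t)}$. For each $\alpha$ list the bad indices by $K_{k(\alpha)}$ functions, and let $f$ avoid all these $\lambda$ functions below $m$.

In both cases $\{t:m(t)>k\}\in D$ for every $k$, by $(*)_2$. So by $(*)_1$, $g(t)=a_{f(t)}(t)$ is a solution, defined arbitrarily on the null set where $f(t)\ge N(t)$.

3) The inequalities follow from (1), (2) and \ref{necessary}, as unstable theories have the fcp. They are strict because they are strict for ultrafilters, by \cite[Ch.VI,\S5]{Shc}.
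\end{proof}

\section{Eliminating simple problems}

No filters appear in this section. In \S3 the tokens will name the generators of a filter, and $R(\beta,u)$ will name finitely many earlier generators which imply that part $u$ of the $\beta$-th problem is consistent.

\begin{hypothesis}\label{hyp}
The \emph{stages} are the ordinals $\beta<2^\lambda$. The \emph{tokens} of stage $0$ are the pairs $(0,\{i,j\})$ with $i<j<\omega_1$. The tokens of stage $\beta\ge1$ are the pairs $(\beta,\alpha)$ with $\alpha<\lambda$. For each $\beta\ge1$ we are given:
\begin{enumerate}
\item[(a)] a simple theory $T_\beta$, and formulas $\varphi_{\beta,\alpha}(x,y_\alpha)$, $\alpha<\lambda$, with a common $x$,
\item[(b)] for each finite $u\subseteq\lambda$, a finite set $R(\beta,u)$ of tokens of stages $<\beta$.
\end{enumerate}
\end{hypothesis}

\begin{definition}
1) A \emph{$\beta$-pattern} is a family of the form
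\[
K=\{u\in[\lambda]^{<\aleph_0}:\{\varphi_{\beta,\alpha}(x,c_\alpha):\alpha\in u\}\text{ is consistent}\},
\]
where the $c_\alpha$ are tuples from a model of $T_\beta$.

2) Let $W$ be a finite set of tokens and $G$ a finite set of non-zero stages. In the following game the \emph{current set} starts as $W$, and there is one round for each $\beta\in G$, in increasing order. The opponent offers a $\beta$-pattern $K$ which contains every $u$ such that $R(\beta,u)$ is included in the current set. The builder answers with some $u\in K$, and the tokens $(\beta,\alpha)$, $\alpha\in u$, are added to the current set.

3) For a family $\cW$ of sets of tokens, $W\vdash_G\cW$ means that the builder has a strategy such that at the end of every completed play the current set includes a member of $\cW$.
\end{definition}

\begin{observation}\label{rules}
1) $W\vdash_G\cW$ is preserved when $W$ or $G$ is enlarged.

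2) Assume every member of $G_1$ is below every member of $G_2$. If $W\vdash_{G_1}\cW_1$, and $V\vdash_{G_2}\cW_2$ for each $V\in\cW_1$, then $W\vdash_{G_1\cup G_2}\cW_2$.

3) If $W_i\vdash_{G_i}\cW_i$ for finitely many $i$ and the $G_i$ are pairwise disjoint, then $\bigcup_iW_i\vdash_{\bigcup_iG_i}\{\bigcup_iV_i:V_i\in\cW_i\}$.
\end{observation}

\begin{proof}
The builder can always answer $\emptyset$. An offer which is legal for a current set is legal for each of its subsets. So the strategies can be run one after the other, or side by side.
\end{proof}

\begin{definition}\label{frame}
A \emph{frame} $\mathbf f$ is a finite subset of $\omega_1$ with an equivalence relation and a partial order in which the predecessors of each element form a chain. Let $i\ne j$ be elements of $\mathbf f$. The token $(0,\{i,j\})$ is \emph{true} in $\mathbf f$ when $i,j$ are comparable and not equivalent. We call $i,j$ \emph{twins} when they are equivalent and not comparable. Let $W_{\mathbf f}$ be the set of tokens true in $\mathbf f$.
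\end{definition}

Our aim is:

\begin{mc}\label{main}
Let $W_i$ be a finite set of tokens for $i<\omega_1$. Then for some frame $\mathbf f$ and some finite $G$,
\[
W_{\mathbf f}\vdash_G\{W_i\cup W_j:i,j\text{ are twins in }\mathbf f\}.
\]
\end{mc}

For the induction we need demands indexed by tuples.

\begin{definition}
Let $d<\omega$ and $F\subseteq{}^d\omega_1$. The \emph{nodes} of $F$ are the initial segments of its members.

1) $F$ is a \emph{tree} when it is non-empty and each node of length $<d$ has uncountably many immediate successors. It is an \emph{$n$-tree} when it is finite and non-empty and each such node has at least $n$ immediate successors. We call $d$ the \emph{height}.

2) $F$ is \emph{fat} when it includes a tree of height $d$.

3) $i\ne j$ are \emph{siblings} in $F$ when $v\cat\langle i\rangle$ and $v\cat\langle j\rangle$ are nodes of $F$ for some $v$.

4) For $S,S'$ of possibly different heights, $S\preceq S'$ means that every member of $S$ is a subsequence of a member of $S'$, and siblings in $S$ are siblings in $S'$. This relation is transitive.

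5) If $G$ assigns a finite set to each member of $F$, let $G[S]=\bigcup_{u\in S}G(u)$, and let $\core(G)$ be the set of $\gamma$ such that $\{u\in F:\gamma\in G(u)\}$ is fat.
\end{definition}

\begin{claim}\label{trees}
1) A countable union of non-fat sets is not fat. The projection of a fat set to any set of coordinates is fat.

2) Let $A$ assign a finite set to each member of a tree $F$. Then there are a tree $F'\subseteq F$ and finite sets $A_v$, for the nodes $v$ of $F'$, such that:
\begin{enumerate}
\item[(a)] $A_v$ increases with $v$, and $A_u=A(u)$ for $u\in F'$,
\item[(b)] the sets $A_{v\cat\langle i\rangle}\setminus A_v$, for all the non-empty nodes $v\cat\langle i\rangle$ of $F'$, are pairwise disjoint,
\item[(c)] if the values of $A$ are subsets of $\omega_1$, then $A_v$ is an initial segment of $A_{v\cat\langle i\rangle}$.
\end{enumerate}
So $A(u)\cap A(u')=A_v$ when $v$ is the longest common initial segment of $u,u'\in F'$.
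\end{claim}

\begin{proof}
1) For $d>0$, a set $X$ is fat iff $\{u:\langle i\rangle\cat u\in X\}$ is fat for uncountably many $i$. Both assertions follow by induction on $d$.

2) Working from the leaves to the root, thin the successors of each node $v$ so that the sets $A_{v\cat\langle i\rangle}$ form an uncountable $\Delta$-system, and let $A_v$ be its root. For (c), discard countably many more successors. Then select nodes in $\omega_1$ steps, starting from the root and returning $\omega_1$ times to each selected node of length $<d$. At each visit to $v$ select a new successor whose difference is disjoint from the countably many differences selected so far. All but countably many successors of $v$ will do.
\end{proof}

Simplicity is used only in the next claim.

\begin{claim}\label{block}
Let $T$ be simple, $\varphi(x,y)$ a formula and $d,n\ge1$. There are $m,n'\ge1$ such that $(A)$ implies $(B)$, where:
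\begin{enumerate}
\item[$(A)$] $S'\subseteq{}^{md}\omega_1$ is an $n'$-tree, a tuple $c_v$ from a fixed model of $T$ is given for each node $v$ of length $d,2d,\dots,md$, and $\{\varphi(x,c_{u\restriction kd}):1\le k\le m\}$ is consistent for every $u\in S'$,
\item[$(B)$] there are $k<m$, a node $v$ of length $kd$ and an $n$-tree $S\subseteq{}^d\omega_1$ such that $v\cat s$ is a node of $S'$ for every $s\in S$, and $\{\varphi(x,c_{v\cat s}):s\in S\}$ is consistent.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose there is a counterexample for every $m,n'$. Let $\nu$ be as in \ref{simple}(2) and $X={}^d\nu$; we define $n$-trees in $X$ as before. By compactness there are tuples $c_\eta$, for the sequences $\eta$ of members of $X$ of countable successor length, such that:
\begin{enumerate}
\item[(a)] the formulas $\varphi(x,c_\eta)$ are consistent along every chain,
\item[(b)] for every $\eta\in{}^{\omega_1>}X$ and every $n$-tree $S\subseteq X$, the set $\{\varphi(x,c_{\eta\cat\langle s\rangle}):s\in S\}$ is inconsistent.
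\end{enumerate}
[Why? Given finitely many of the indices, restrict them to a finite set of ordinals which contains the last place of each, and the first place of difference of each incomparable pair. This keeps them distinct, and preserves the chains and the configurations in (b). After renaming the finitely many entries, the result embeds in any counterexample with $m,n'$ large enough.]

We choose $\eta\in{}^{\omega_1}X$ by induction so that $\varphi(x,c_{\eta\restriction(\xi+1)})$ forks over $C_\xi=\{c_{\eta\restriction(\zeta+1)}:\zeta<\xi\}$ for every $\xi$. If we are stuck at $\xi$, then none of the formulas $\varphi(x,c_{(\eta\restriction\xi)\cat\langle s\rangle})$, $s\in X$, forks over $C_\xi$. Apply \ref{simple}(2) at each node of $X$, from the leaves to the root, each time choosing $n$ successors and taking the conjunction of their formulas. We get an $n$-tree $S\subseteq X$ whose conjunction does not fork over $C_\xi$, contradicting (b). So $\eta$ exists, and by (a) this contradicts \ref{simple}(1).
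\end{proof}

\begin{definition}
1) A \emph{task} is a triple $\mathbf t=(F,W,n)$, where $F$ is a tree, $W$ assigns a finite set of tokens to each member of $F$, and $1\le n<\omega$. It is \emph{below $\beta$} when all these tokens have stage $<\beta$.

2) Let $\mathbf t'=(F',W',n')$ be a task, and let $G$ assign a finite set of non-zero stages to each member of $F'$. We say $\mathbf t$ \emph{reduces to $\mathbf t'$ by $G$} when for every $n'$-tree $S'\subseteq F'$
\[
W'[S']\vdash_{G[S']}\{W[S]:S\subseteq F\text{ is an $n$-tree and }S\preceq S'\}.
\]
The reduction is \emph{in} an interval of stages when all the values of $G$ are subsets of it.
\end{definition}

A reduction remains one when we shrink $F'$ to a subtree or increase $n'$, and this does not enlarge the core. Also, to reduce $\mathbf t$ it suffices to reduce its restriction to a subtree of $F$.

\begin{claim}\label{compose}
Assume $\mathbf t$ reduces to $\mathbf t'$ by $G$ in $[\sigma,\beta)$, and $\mathbf t'$ reduces to $\mathbf t''$ by $G'$ in $[\sigma',\sigma)$. Then $\mathbf t$ reduces to $\mathbf t''$ by some $G''$ in $[\sigma',\beta)$ with $\core(G'')\subseteq\core(G)\cup\core(G')$.
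\end{claim}

\begin{proof}
For $u\in F''$ let
\[
G''(u)=G'(u)\cup\textstyle\bigcup\{G(u'):u'\in F'\text{ is a subsequence of }u\}.
\]
This is a reduction by \ref{rules}(1),(2). Let $\gamma\in\core(G'')\setminus\core(G')$. There are finitely many ways to take a subsequence. So for one of them, for a fat set of $u$ the corresponding subsequence $u'$ satisfies $\gamma\in G(u')$. Projecting this set, $\gamma\in\core(G)$ by \ref{trees}(1).
\end{proof}

\begin{claim}\label{one}
Let $\beta\ge1$. Every task $(F,W,n)$ below $\beta+1$ of height $d\ge1$ reduces to a task below $\beta$ by the constant function $\{\beta\}$.
\end{claim}

\begin{proof}
Let $s(u)=\{\alpha:(\beta,\alpha)\in W(u)\}$, and let $W^-(u)$ consist of the tokens in $W(u)$ of stage $<\beta$. As $T_\beta$ is countable, by \ref{trees}(1) we may assume that $\bigwedge_{\alpha\in s(u)}\varphi_{\beta,\alpha}(x,y_\alpha)$ is, up to renaming the parameter variables, one formula $\varphi(x,y)$ for all $u\in F$. Take $m,n'$ from \ref{block}. Let
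\[
F'=\{u_1\cat\dots\cat u_m:u_1,\dots,u_m\in F\},
\]
which is a tree, and let
\[
W'(u_1\cat\dots\cat u_m)=R\big(\beta,\,s(u_1)\cup\dots\cup s(u_m)\big)\cup W^-(u_1)\cup\dots\cup W^-(u_m).
\]

Let $S'\subseteq F'$ be an $n'$-tree. In the game starting from $W'[S']$, suppose the opponent offers $K$, given by parameters $c_\alpha$. To a node $u_1\cat\dots\cat u_k$ of $S'$ attach the tuple $\langle c_\alpha:\alpha\in s(u_k)\rangle$. As the offer is legal, \ref{block}$(A)$ holds. So let $S$ be as in \ref{block}$(B)$. Then $S\subseteq F$, $S\preceq S'$, and $\bigcup_{u\in S}s(u)\in K$. The builder answers with this union. As $W^-[S]\subseteq W'[S']$, the current set now includes $W[S]$.
\end{proof}

We cannot just iterate \ref{one}, as the stages appearing in a task need not have a last member. So we distinguish between stages shared by many branches, which \ref{one} eliminates, and stages which each branch can handle alone.

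\begin{claim}\label{reduce}
Let $1\le\beta_*\le2^\lambda$ and let $\mathbf t$ be a task below $\beta_*$. Then there is a finite $H\subseteq[1,\beta_*)$ such that, for every $\sigma\in[1,\beta_*]$, the task $\mathbf t$ reduces to a task below $\sigma$ by some $G$ in $[\sigma,\beta_*)$ with $\core(G)\subseteq H$.
\end{claim}

\begin{proof}
We use induction on $\beta_*$, and for fixed $\beta_*$ induction on the height $d$ of $\mathbf t=(F,W,n)$.

\smallskip\noindent
\underline{Case 1}: $d=0$.

We have a single finite set of tokens. If its top stage $\beta$ is not $0$, replace its tokens $(\beta,\alpha)$, $\alpha\in u$, by $R(\beta,u)$, and repeat. The top stage decreases, so the process ends. Let $H$ be the set of stages replaced. Given $\sigma$, stop when all the stages are $<\sigma$, and let $G(\langle\rangle)$ be the set of stages replaced so far. Starting from the remaining tokens, the builder answers at each of these stages with the corresponding $u$. By induction on the rounds the set $R(\beta,u)$ is already present, so this answer is available.

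\smallskip\noindent
\underline{Case 2}: $d>0$.

For each node $\langle i\rangle$ of $F$ let $\mathbf t_i=(F_i,W_i,n)$, where $F_i=\{u:\langle i\rangle\cat u\in F\}$ and $W_i(u)=W(\langle i\rangle\cat u)$. The induction hypothesis on $d$ gives a finite set $H_i$ for $\mathbf t_i$. Keeping uncountably many $i$, we may assume that the $H_i$ form a $\Delta$-system with root $H_*$.

\begin{enumerate}
\item[$(*)$] If $\sigma\in[1,\beta_*]$ and $H_*\subseteq\sigma$, then $\mathbf t$ reduces to a task below $\sigma$, of positive height, by some $G$ in $[\sigma,\beta_*)$ with empty core.
\end{enumerate}
[Why? Reduce $\mathbf t_i$ to $(F'_i,W'_i,n'_i)$ below $\sigma$ by $G_i$ in $[\sigma,\beta_*)$, with $\core(G_i)\subseteq H_i$. Keeping uncountably many $i$, we may assume that the $F'_i$ have one height and that $n'_i=n'\ge n$. Let $F'$ consist of the sequences $\langle i\rangle\cat u$ with $u\in F'_i$, and put $W'(\langle i\rangle\cat u)=W'_i(u)$ and $G(\langle i\rangle\cat u)=G_i(u)$.

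A member of $\core(G)$ belongs to $\core(G_i)$ for uncountably many $i$, hence to $H_*$; but it is $\ge\sigma$. So $\core(G)=\emptyset$. Shrink $F'$ by applying \ref{trees}(2) to $G$. The set attached to the root is included in the core, so it is empty. Hence $G(u)\cap G(u')=\emptyset$ whenever $u,u'\in F'$ have different first entries.

Now let $S'\subseteq F'$ be an $n'$-tree. It has at least $n$ nodes $\langle i\rangle$, and above each of them an $n'$-tree $S'_i\subseteq F'_i$. The sets $G_i[S'_i]$ are pairwise disjoint. So by \ref{rules}(3) the builder can obtain $W_i[S_i]$ for all these $i$ together, for some $n$-trees $S_i\subseteq F_i$ with $S_i\preceq S'_i$. The sequences $\langle i\rangle\cat u$ with $u\in S_i$ form an $n$-tree $S\preceq S'$, and the builder has obtained $W[S]$.]

If $H_*=\emptyset$ then $H=\emptyset$ works, by $(*)$. Otherwise let $\beta=\max H_*$. By $(*)$ reduce $\mathbf t$ to a task $\mathbf t'$ below $\beta+1$, with empty core. By \ref{one} reduce $\mathbf t'$ to a task $\mathbf t''$ below $\beta$. As $\beta<\beta_*$, the induction hypothesis applies to $\mathbf t''$, whatever its height, and gives a finite set $H''$. Let $H=H''\cup\{\beta\}$. For $\sigma>\beta$ use $(*)$. For $\sigma\le\beta$ compose the three reductions by \ref{compose}.
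\end{proof}

\begin{proof}[Proof of \ref{main}]
Apply \ref{reduce} with $\sigma=1$ to the task $({}^1\omega_1,\langle i\rangle\mapsto W_i,2)$. It reduces by some $G$ to a task $(F',W',n')$ with tokens of stage $0$ only. For $u\in F'$ let $A(u)\subseteq\omega_1$ consist of the entries of $u$ and the ordinals $i,j$ with $(0,\{i,j\})\in W'(u)$. Shrink $F'$ as in \ref{trees}(2).

For each node $v\cat\langle i\rangle$ we have $i\in A_{v\cat\langle i\rangle}$, since $i\in A(u)$ for every $u$ extending this node. Discarding finitely many successors of each node, we may assume $i\notin A_v$. So by \ref{trees}(2)(b):
\begin{enumerate}
\item[$(*)$] each ordinal $i$ is the last entry of at most one node, and in this case $i\in A(u)$ iff $u$ extends that node.
\end{enumerate}

Fix an $n'$-tree $S'\subseteq F'$. We define a frame $\mathbf f$ on $A[S']$. Put $i$ below $j$ when $i<j$ and both belong to $A(u)$ for some $u\in S'$. By \ref{trees}(2)(c), the set of predecessors of $j$ is $A(u)\cap j$ for any $u\in S'$ with $j\in A(u)$. So this is a partial order as required. Let $i,j$ be equivalent when they are equal or are siblings in $S'$. By $(*)$ this is an equivalence relation, and no $A(u)$ contains two siblings. Hence $W'[S']\subseteq W_{\mathbf f}$, and siblings in $S'$ are twins in $\mathbf f$.

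So from $W_{\mathbf f}$, using $G[S']$, the builder can obtain $\bigcup\{W_i:\langle i\rangle\in S\}$ for some $2$-tree $S\preceq S'$. Two distinct members of $S$ give siblings in $S'$, and we are done.
\end{proof}

\section{The filter}

Fix $\lambda>\aleph_0$. Consider the finite partial functions $p$ on $2^\lambda$ such that $p(0)$, if defined, is a frame, and $p(\beta)\in[\lambda]^{<\aleph_0}$ for the other $\beta$ in the domain. Order them by extension, and let $\gB$ be the Boolean completion. Write $[\beta\mapsto v]$ for the element given by $\{(\beta,v)\}$, and let $\gB_\beta$ be the complete subalgebra generated by the coordinates $<\beta$.

The algebra $\gB$ is $\lambda^+$-c.c.\ and has cardinality $2^\lambda$. As ${\rm cf}(2^\lambda)>\lambda$, each subset of $\gB$ of cardinality $\le\lambda$ is included in some $\gB_\beta$ with $\beta<2^\lambda$. We also have \emph{independence}: if $0<\mathbf b\in\gB_\beta$ then $\mathbf b\cap[\beta\mapsto v]>0$. Let $\mathbf j,D_0$ be as in \ref{exist}.

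\begin{definition}
1) A \emph{request of the first kind} is a triple $(T,\langle\varphi_\alpha:\alpha<\lambda\rangle,\langle\mathbf a_u:u\in[\lambda]^{<\aleph_0}\rangle)$ such that $T$ is simple and, for some $M\models T$ and some functions $c_\alpha$,
\[
\mathbf a_u=\mathbf j\big(\tv{\exists x\textstyle\bigwedge_{\alpha\in u}\varphi_\alpha(x,c_\alpha)}\big)\quad\text{for every }u.
\]

2) A \emph{request of the second kind} is a sequence $\langle\mathbf d_\alpha:\alpha<\lambda\rangle$ from $\gB$.
\end{definition}

Up to renaming the vocabularies there are $2^\lambda$ requests. Assign a request to each stage $\beta\ge1$ so that each appears cofinally often.

\begin{definition}\label{construct}
By induction on the stage we attach an element $\mathbf x_\tau\in\gB_{\beta+1}$ to each token $\tau$ of stage $\beta$. For a finite set $W$ of tokens let $\mathbf x_W=\bigcap_{\tau\in W}\mathbf x_\tau$. Let $E_\beta$ be the filter on $\gB_\beta$ generated by the $\mathbf x_\tau$ of stages $<\beta$.

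For $\tau$ of stage $0$ let $\mathbf x_\tau=\sup\{[0\mapsto\mathbf f]:\tau\in W_{\mathbf f}\}$. For $\beta\ge1$ there are two cases.
\begin{enumerate}
\item[(a)] The request at $\beta$ is of the first kind and all its $\mathbf a_u$ belong to $E_\beta$. Call its components $T_\beta,\varphi_{\beta,\alpha},\mathbf a_{\beta,u}$, and let
\[
\mathbf x_{\beta,\alpha}=\sup\{\mathbf a_{\beta,u}\cap[\beta\mapsto u]:\alpha\in u\}.
\]
\item[(b)] Otherwise. If the request is a sequence $\langle\mathbf d_\alpha:\alpha<\lambda\rangle$ from $\gB_\beta$ use it, and if not let every $\mathbf d_\alpha$ be $0$. Let
\[
\mathbf x_{\beta,\alpha}=[\beta\mapsto\emptyset]\cup(1-\mathbf d_\alpha).
\]
Let $T_\beta$ be any simple theory, $\varphi_{\beta,\alpha}=(x=x)$ and $\mathbf a_{\beta,u}=1$.
\end{enumerate}
In both cases choose a finite set $R(\beta,u)$ of tokens of stages $<\beta$ with $\mathbf x_{R(\beta,u)}\le\mathbf a_{\beta,u}$. So Hypothesis \ref{hyp} holds.

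Let $E$ be the filter on $\gB$ generated by all the $\mathbf x_\tau$, and let $D=\mathbf j^{-1}(E)$.
\end{definition}

\begin{claim}\label{basic}
1) For every $\beta\ge1$ and finite $u\subseteq\lambda$ there is $v$ with $\mathbf a_{\beta,u}\cap[\beta\mapsto v]\le\bigcap_{\alpha\in u}\mathbf x_{\beta,\alpha}$.

2) $E\cap\gB_\beta=E_\beta$ for $\beta\ge1$, and $D$ is a proper regular filter.

3) $D$ saturates every simple theory. In particular it has gluing.
\end{claim}

\begin{proof}
1) Take $v=u$ in case (a) and $v=\emptyset$ in case (b).

2) Let $\mathbf b\in E\cap\gB_\beta$. Choose $W$ with $\mathbf x_W\le\mathbf b$ whose top stage $\gamma$ is minimal, and suppose $\gamma\ge\beta$. Write $W=W^-\cup(\{\gamma\}\times u)$, with $W^-$ below $\gamma$. By part (1) and independence, $\mathbf x_{W^-}\cap\mathbf a_{\gamma,u}\le\mathbf b$. So $W^-\cup R(\gamma,u)$ contradicts the minimality. Any finitely many tokens of stage $0$ are true in some frame, so $E_1$ is proper, hence so is $E$. Lastly, $D\supseteq D_0$ is regular.

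3) Consider a problem in a model of a simple theory, with sets $A_u\in D$. By part (2), the corresponding request is treated by case (a) at some stage $\beta$. The elements $[\beta\mapsto v]$ are pairwise disjoint and $\mathbf a_{\beta,v}$ decreases with $v$, so $\bigcap_{\alpha\in u}\mathbf x_{\beta,\alpha}\le\mathbf j(A_u)$. Choose $B_\alpha$ with $\mathbf j(B_\alpha)=\mathbf x_{\beta,\alpha}$. Then
\[
C_u=\bigcap_{v\subseteq u}\Big(A_v\cup\big(\lambda\setminus\bigcap_{\alpha\in v}B_\alpha\big)\Big)
\]
belongs to $D_0$ and decreases with $u$. Let the sets $C'_\alpha\in D_0$ be given by goodness. The sets $B_\alpha\cap C'_\alpha\in D$ are as in \ref{refine}(1). Gluing follows by \ref{necessary}.
\end{proof}

We now lift the coordinate $0$ to $\lambda$. For each of the $\aleph_1$ frames choose $I_{\mathbf f}\subseteq\lambda$ with $\mathbf j(I_{\mathbf f})=[0\mapsto\mathbf f]$. These sets are pairwise disjoint modulo $D_0$. By goodness we can intersect them with members of $D_0$ to make them pairwise disjoint. The complement of their union is mapped to $0$, so we may assume that they partition $\lambda$. Let $\mathbf f_t=\mathbf f$ for $t\in I_{\mathbf f}$. For a token $\tau$ of stage $0$ we have $\mathbf j(\{t:\tau\in W_{\mathbf f_t}\})\ge\mathbf x_\tau$, so this set belongs to $D$.

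\begin{claim}\label{twins}
1) If $B_i\in D$ for $i<\omega_1$, then there are $i\ne j$ and $t\in B_i\cap B_j$ such that $i,j$ are twins in $\mathbf f_t$.

2) $D$ saturates no non-simple theory.
\end{claim}

\begin{proof}
1) Choose finite sets $W_i$ with $\mathbf x_{W_i}\le\mathbf j(B_i)$, and let $\mathbf f,G$ be given by Main Claim \ref{main}. We play against the builder's strategy. Along the play we build an increasing sequence of ultrafilters on the algebras $\gB_\beta$, containing $\mathbf x_\tau$ for every $\tau$ in the current set. Start with an ultrafilter on $\gB_1$ containing $[0\mapsto\mathbf f]$.

In the round for $\beta\in G$, extend the last ultrafilter to an ultrafilter $P$ on $\gB_\beta$, and offer $K=\{u:\mathbf a_{\beta,u}\in P\}$. This is a $\beta$-pattern. In case (b) of \ref{construct} that is clear. In case (a), extend $P$ to $\gB$, pull it back by $\mathbf j$ to an ultrafilter on $\lambda$, and apply \L o\'s's theorem. The offer is legal by the choice of the sets $R(\beta,u)$. If the builder answers $u$, take $v$ from \ref{basic}(1). By independence $P\cup\{[\beta\mapsto v]\}$ extends to an ultrafilter on $\gB_{\beta+1}$, and this contains $\mathbf x_{\beta,\alpha}$ for $\alpha\in u$.

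The final ultrafilter contains $[0\mapsto\mathbf f]$, $\mathbf x_{W_i}$ and $\mathbf x_{W_j}$ for some twins $i,j$ of $\mathbf f$. So $I_{\mathbf f}\cap B_i\cap B_j\ne\emptyset$.

2) Let $T$ be non-simple and $\varphi$ as in \ref{simple}(3). For $i$ in $\mathbf f_t$ define $c_i(t)$ as follows. In the case ${\rm TP}_1$, embed the partial order of $\mathbf f_t$ into ${}^{\omega>}\omega$, preserving incomparability, and let $c_i(t)=b_\eta$ where $\eta$ is the image of $i$. In the case ${\rm TP}_2$, number the elements and the equivalence classes of $\mathbf f_t$, and let $c_i(t)=b_{r,\ell}$ when $i$ is the $\ell$-th element and lies in the $r$-th class. For $i$ outside $\mathbf f_t$ let $c_i(t)$ be any of the parameters.

If all the pairs from a finite set $u$ give tokens true in $\mathbf f_t$, then $\{\varphi(x,c_i(t)):i\in u\}$ is consistent. So $\langle\varphi(x,c_i):i<\omega_1\rangle$, padded with trivial formulas, is a problem. If $i,j$ are twins in $\mathbf f_t$ then $\varphi(x,c_i(t))$ and $\varphi(x,c_j(t))$ are contradictory. So by part (1) there is no solution.
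\end{proof}

It remains to pass from atomic to full saturation.

\begin{claim}\label{algebra}
$\cP(\lambda)/D$ is an atomless $\lambda^+$-saturated Boolean algebra.
\end{claim}

\begin{proof}
We work in the isomorphic algebra $\gB/E$.
\begin{enumerate}
\item[$(*)$] Let $C$ be a subalgebra of cardinality $\le\lambda$ and $J$ an ideal of $C$, possibly improper. There are disjoint $e_0,e_1$ such that for $c\in C$ and $\ell<2$ we have $c\cap e_\ell=0$ iff $c\in J$.
\end{enumerate}
[Why? Let $\langle\mathbf d_\alpha:\alpha<\lambda\rangle$ represent the members of $J$. Take a stage $\beta$ with this request such that $\gB_\beta$ contains the $\mathbf d_\alpha$ and representatives of all the members of $C$. Let $e_\ell$ be the class of $[\beta\mapsto\{\ell\}]$. The generators $\mathbf x_{\beta,\alpha}$ make $e_\ell$ disjoint from the members of $J$. Conversely, suppose $\mathbf c\in\gB_\beta$ represents an element disjoint from $e_\ell$. By \ref{basic}(2) there are $\mathbf b\in E_\beta$ and a finite $u$ with
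\[
\mathbf c\cap\mathbf b\cap[\beta\mapsto\{\ell\}]\cap\textstyle\bigcap_{\alpha\in u}(1-\mathbf d_\alpha)=0.
\]
By independence $\mathbf c\cap\mathbf b\le\bigcup_{\alpha\in u}\mathbf d_\alpha$.]

Taking $J=\{0\}$ shows that the algebra is atomless, so its theory eliminates quantifiers. Hence a complete $1$-type over such a $C$ is determined by the two ideals $J_0=\{c:c\le x\}$ and $J_1=\{c:c\cap x=0\}$. By separation there is $s$ above the members of $J_0$ and disjoint from those of $J_1$. Apply $(*)$ to the ideal generated by $J_0\cup J_1$, and let $y=(s\cup e_0)-e_1$. Then $y$ is also above $J_0$ and disjoint from $J_1$.

If $c\in C$ and $c\le y$, then $c\cap e_1=0$, so $c\le c_0\cup c_1$ for some $c_0\in J_0$ and $c_1\in J_1$. As $c\cap c_1=0$, we get $c\in J_0$. Similarly, using $e_0$, if $c\cap y=0$ then $c\in J_1$. So $y$ realizes the type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
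Clause (c) implies (b) trivially, and (b) implies (a) by \ref{refine}(2) and \ref{twins}(2). So let $T$ be simple and $M\models T$. Let $p(x)$ be a type in $M^\lambda/D$ whose parameters are represented by a set $C$ of $\le\lambda$ functions.

We use the Feferman--Vaught theorem for reduced products \cite[\S6.3]{CK}. For each formula $\Phi(x,z)$ it gives formulas $\varphi_1,\dots,\varphi_k$ and a formula $\Psi$ in the language of Boolean algebras such that
\[
M^\lambda/D\models\Phi(g,c)\quad\text{iff}\quad\cP(\lambda)/D\models\Psi\big(\tv{\varphi_1(g,c)},\dots,\tv{\varphi_k(g,c)}\big).
\]
Take a variable $v_\varphi$ for each formula $\varphi(x,c)$ with parameters from $C$. Consider the following $\le\lambda$ conditions in $\cP(\lambda)/D$:
\begin{enumerate}
\item[$\bullet$] $\Psi(v_{\varphi_1},\dots,v_{\varphi_k})$, for each $\Phi(x,c)\in p$,
\item[$\bullet$] $v_{\neg\varphi}=1-v_\varphi$,
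\item[$\bullet$] $v_{\varphi_1}\cap\dots\cap v_{\varphi_n}\le\tv{\exists x(\varphi_1\wedge\dots\wedge\varphi_n)}$, for any $\varphi_1,\dots,\varphi_n$.
\end{enumerate}
Any finitely many of them are satisfied by $v_\varphi=\tv{\varphi(g,c)}$, where $g$ realizes a suitable finite part of $p$. So by \ref{algebra} all of them are satisfied, say by the classes of sets $B_\varphi$.

Choose functions $d_\varphi,d'_\varphi$ into $M$ which agree exactly on $B_\varphi$. By the third condition the formulas $\varphi(x,c)\vee d_\varphi\ne d'_\varphi$ form a problem, and by \ref{basic}(3) it has a solution $g$. So $B_\varphi\subseteq_D\tv{\varphi(g,c)}$ for every $\varphi$. Applying this to $\neg\varphi$ as well, the two sets are equal modulo $D$. By the first condition $g$ realizes $p$.
\end{proof}

Lastly, we isolate what would be needed to get an ultrafilter.

\begin{conclusion}\label{ultra}
There is a proper filter $D^*\supseteq D$ with the following property. Let $U\supseteq D^*$ be an ultrafilter such that any $\lambda$ members of $U$ have a lower bound modulo $D^*$ which belongs to $U$. Then $U$ saturates exactly the simple theories.
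\end{conclusion}

\begin{proof}
For $i<\omega_1$ let $P_i(t)$ be the family of subsets of $\mathbf f_t$ which contain $i$ and contain no twins. Let $\cI$ be the corresponding ideal from \ref{local}. It is proper by \ref{twins}(1); let $D^*$ be the dual filter. Let $U$ be as above. If $A\setminus A_\alpha\in\cI$ for all $\alpha<\lambda$, then by \ref{local} we can remove one member of $\cI$ from $A$ and get $A\subseteq_DA_\alpha$ for all $\alpha$. So any $\lambda$ members of $U$ have a $\subseteq_D$-lower bound in $U$.

Given a problem for $U$ in a model of a simple theory, let $A\in U$ be such a lower bound of its sets $A_u$. Make its formulas trivial off $A$, by adding a disjunct $d\ne d'$. We get a problem for $D$, and a solution of it solves the original problem modulo $U$.

Suppose the problem in the proof of \ref{twins}(2) has a solution $g$ modulo $U$. Let $A\in U$ be a $\subseteq_D$-lower bound of the sets $B_i=\tv{\varphi(g,c_i)}$. Then the function $t\mapsto\{i\in\mathbf f_t:t\in B_i\}$ works on $A$. So $A\in\cI$, contradicting $U\supseteq D^*$.
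\end{proof}

\end{document}
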